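\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Oc}{\mathcal{O}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\BPS}{\mathcal{BPS}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\Yf}{\mathfrak{Y}}
\newcommand{\nil}{\mathrm{nil}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{definition}
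\newtheorem{definition}{Definition}[section]
\newtheorem{construction}[definition]{Construction}
\newtheorem{rmk}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}

\begin{document}

\title{$\chi$-independence for K3-surfaces in arbitrary characteristic\\ via nearby cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Toda's $\chi$-independence conjecture for K3 and abelian surfaces over an algebraically closed field of any characteristic, for every effective curve class and every polarisation. To this end we establish purity, the decomposition theorem and cohomological integrality for stacks of semistable sheaves on these surfaces in characteristic $p$, with no lower bound on $p$. The same results hold for Higgs bundles. They follow from their complex counterparts by a local acyclicity theorem for these singular stacks in mixed characteristic, whose proof uses neither formality nor \'etale slices.
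\end{abstract}

\tableofcontents

\section{Introduction}

The aim of this article is to remove the hypothesis on the characteristic from the $\chi$-independence theorem for symplectic surfaces. This statement was conjectured by Toda \cite[Conjecture 1.2]{To} and proven over the complex numbers in \cite{GWZ} and \cite{DHKSV}.

Let $k$ be an algebraically closed field, $\ell$ a prime invertible in $k$, and $(X,H)$ a polarised K3 or abelian surface over $k$. For a Mukai vector $v$ we denote by $p_v\colon \BM_v\to \M_v$ the map from the stack of Gieseker-semistable sheaves to its moduli space, and we put
\[K_v=(p_v)_!\,\Ql[v^2](v^2/2).\]
Pushforward along the direct sum maps defines a symmetric monoidal product $\boxdot$ on complexes on the spaces $\M_v$. Over $\Cb$, the BPS sheaves are the unique semisimple perverse sheaves $\BPS_v$ on $\M_v$ which satisfy the integrality relation
\begin{equation}\label{eq:int}
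\bigoplus_{v}K_v\;\cong\;\Sym_{\boxdot}\Big(\bigoplus_{v\neq 0}\ \bigoplus_{j\geq 0}\BPS_v[2j]\Big),
\end{equation}
where $v$ runs through the Mukai vectors with a fixed reduced Hilbert polynomial. We use \eqref{eq:int} as the definition over any $k$; this is justified by Theorem \ref{thm:int} below.

For $v=(0,\beta,\chi)$ we write $\M_{\beta,\chi}$ and $\BPS_{\beta,\chi}$. The Fitting support defines a proper map $h\colon \M_{\beta,\chi}\to B_\beta$ to the scheme of effective divisors of class $\beta$.

\begin{theorem}[$\chi$-independence in arbitrary characteristic]\label{thm:chi}
For every effective class $\beta$ and all $\chi,\chi'\in\Zb$ there is an isomorphism
\[h_*\BPS_{\beta,\chi}\cong h_*\BPS_{\beta,\chi'}\]
in $D^b_c(B_\beta,\Ql)$, and this complex does not depend on $H$. In particular, $H^*(\M_{\beta,\chi},\BPS_{\beta,\chi})$ is independent of $\chi$ as a graded vector space with its perverse filtration.
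\end{theorem}

The surface may be supersingular, and the characteristic may be $2$ or divide $(\beta,\chi)$. The existence of the BPS sheaves is our second result. It holds in every rank.

\begin{theorem}[Purity and integrality]\label{thm:int}
Let $(X,H)$ be a polarised K3 or abelian surface over $k$.
\begin{enumerate}
\item[(a)] There are semisimple perverse sheaves $\BPS_v$, unique up to isomorphism, which satisfy \eqref{eq:int}. In particular, $K_v$ is a direct sum of shifted simple perverse sheaves.
\item[(b)] If $k=\Fp$, then $K_v$ is pure of weight $0$.
\item[(c)] If $v=mv_0$ with $v_0$ primitive, $v_0^2>0$, and $H$ is generic for $v$, then $\BPS_v$ is the degree $m$ part of the free Lie algebra on $\bigoplus_{j\geq1}\IC_{\M_{jv_0}}$.
\end{enumerate}
\end{theorem}

Both theorems also hold for Higgs bundles on a curve of genus at least $2$, see Theorem \ref{thm:higgs}.

\subsubsection*{Overview of previous results}

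Over $\Cb$, cohomological $\chi$-independence is due to Maulik--Shen \cite{MS} for toric del Pezzo surfaces and to Kinjo--Koseki \cite{KK} for Higgs bundles. For K3 surfaces the numerical statement was proven by Maulik--Thomas \cite{MT}. Groechenig--Wyss--Ziegler \cite[Theorem 5.1]{GWZ} obtained the sheaf-theoretic statement for ample, base-point free classes on complex K3 and abelian surfaces, using the $p$-adic integrals of \cite{COW}. At the same time, all effective classes were treated by means of Hecke operators \cite[Theorem 1.2]{DHKSV}.

\begin{theorem}[Davison--Hennecart--Kinjo--Schiffmann--Vasserot]\label{thm:DHKSV}
Theorem \ref{thm:chi} holds for $k=\Cb$.
\end{theorem}

The complex version of Theorem \ref{thm:int} is due to Davison \cite{Da24} and Davison--Hennecart--Schlegel Mejia \cite{DHS22,DHS23}. It rests on a formality theorem, by which $\BM_v$ is \'etale-locally a stack of modules over a preprojective algebra. In \cite[Sections 2 and 3]{GWZ} this local description is spread out to residue characteristics which are large in terms of $X$ and $v$. For a given prime $p$ this approach is not available. The proof of formality requires characteristic zero, and the stabiliser groups are not linearly reductive, so that Luna's slice theorem does not apply.

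When semistability and stability agree, the moduli spaces are smooth and their cohomology specialises for general reasons. This is exploited for Higgs bundles in \cite{dCMSZ}. Our results concern the singular case.

\subsubsection*{Methods}

We lift $X$ to a complete discrete valuation ring $\Oc$ of characteristic zero and show that, in spite of the singularities, $K_v$ has no vanishing cycles.

\begin{theorem}[Local acyclicity]\label{thm:acyclic-intro}
Let $X/\Oc$ be a polarised family of K3 or abelian surfaces, and let $x\in\M_v(k)$ be a polystable sheaf on the special fibre. Assume that the first Chern class of every stable summand of $x$ comes from a line bundle on $X$. Then the vanishing cycles of $(p_v)_!\Zb/\ell^n$ are zero at $x$.
\end{theorem}

Noncommutative deformation theory describes $\BM_v$ near $x$ by representations $w$ of a quiver, subject to a relation $\mu(w)=0$. The relation is a power series of which we know only two things: its quadratic term is the preprojective relation, and its trace is a redundant equation. We make no attempt to remove the higher terms. Instead we pass to the hypersurface $\tr(\xi\mu(w))=0$ in the space of pairs $(w,\xi)$. At a semisimple pair, this hypersurface is either smooth or formally a cone with smooth vertex, and in both cases the vanishing cycles are zero. A contraction argument and a recursion over framed moduli spaces then show that the other pairs contribute nothing. The hypersurface and the splitting by eigenvalues of $\xi$ are modelled on dimensional reduction and on Davison's support lemma \cite{Da23}.

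A supersingular surface cannot be lifted together with all of its line bundles. We therefore apply Theorem \ref{thm:acyclic-intro} to a generic refinement of the stability condition, using a different lift for each ray of Mukai vectors. The results are combined by wall-crossing in characteristic $p$.

\begin{rmk}
The complex theorems are inputs to our proof. The isomorphism in Theorem \ref{thm:chi} is geometric, and we do not prove that it is compatible with Frobenius. In \cite[Section 3.3]{GWZ}, BPS sheaves over finite fields are defined by generators and relations from intersection complexes. For generic polarisations this agrees with our definition by Proposition \ref{prop:generic}. For other polarisations we do not compare the two definitions in positive characteristic.
\end{rmk}

Section \ref{sec:local} constructs the local models and the lifts. Theorem \ref{thm:acyclic-intro} is proven in Section \ref{sec:nearby} and Theorem \ref{thm:int} in Section \ref{sec:bps}. In Section \ref{sec:chi} we deduce $\chi$-independence.

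\section{Local models of moduli}\label{sec:local}

Throughout, $\Oc$ is a complete discrete valuation ring with uniformiser $\pi$, residue field $k$ and geometric generic point $\bar\eta$. All sheaf-theoretic functors are derived. GIT quotients over $\Oc$ are understood in the sense of Seshadri \cite{Se}. They commute with base change up to universal homeomorphisms, which do not affect \'etale sheaves and will be ignored.

\subsection{Definitions}

Let $X$ be a K3 or abelian surface over $k$, or a family of such over $\Oc$, with an ample line bundle $H$. The Mukai pairing is $\langle v(E),v(F)\rangle=-\chi(E,F)$. By \cite{La04}, $\BM_v$ is a quotient of an open subscheme of a Quot scheme by a general linear group, and $\M_v$ is the corresponding projective GIT quotient.

We need a refinement of Gieseker stability, in the spirit of \cite{MW}. Let $L$ be a line bundle on $X$. Write $a(E)$ for the leading coefficient of the Hilbert polynomial of $E$ and put
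\[\nu(E)=\frac{c_1(E)\cdot L}{a(E)}.\]
This is a slope function on the abelian category of $H$-semistable sheaves with a given reduced Hilbert polynomial. Its semistable objects are called \emph{$(H,L)$-semistable} and form an open substack $\BM_v^L\subset\BM_v$. By the Hilbert--Mumford criterion, $\BM^L_v$ is the semistable locus, relative to $\M_v$, of a combination of the line bundles $\det R\Gamma(E\otimes H^i\otimes L^j)$. It therefore has a GIT quotient $\M_v^L$, which comes with a projective morphism $c\colon\M_v^L\to\M_v$. For trivial $L$ we recover Gieseker stability.

Until Subsection \ref{sub:wall} we fix $(H,L)$ and drop $L$ from the notation. We write $w\preceq v$ if $w$ is the Mukai vector of a non-zero direct summand of a polystable sheaf in $\M_v(k)$. By boundedness there are finitely many such $w$. The stability condition is \emph{generic for $v$} if all of them are proportional to $v$. For $x\in\M_v(k)$ we denote by $\BM_x$ the reduced fibre of $p_v$.

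We recall the approximation by proper maps used in \cite{DM}.

\begin{construction}[Framings]\label{con:frame}
Let $q\colon\Yf\to Y$ be either $\BM_v\to\M_v$, or the map from a stack of quiver representations to its GIT quotient. Let $\mathcal V$ be the vector bundle on $\Yf$ whose fibre is $H^0(E\otimes H^n)$ for a fixed $n\gg0$, respectively the underlying vector space. Let $P\subset\mathcal V^{\oplus b}$ be the open substack of $b$-tuples of vectors which lie in no proper subobject.

This is a GIT semistable locus on which all stabilisers are trivial, so $P$ is proper over $Y$. Its complement has codimension at least $b-\operatorname{rk}\mathcal V$ in every fibre of $\mathcal V^{\oplus b}$. Hence, for a bounded complex $\mathcal F$, both $q_*\mathcal F$ and $q_!\mathcal F$ agree in any given range of degrees with a shift of the pushforward of $\mathcal F|_P$, once $b$ is large. The same is true after any base change on $Y$. In particular, $q_*$ and $q_!$ commute with base change and with nearby cycles.
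\end{construction}

\subsection{Preprojective relations}

Let $Q$ be a finite quiver and $\widehat T$ its path algebra over $\Oc$, completed at the ideal $\nf$ generated by $\pi$ and the arrows. For a dimension vector $d$, let $W_d$ be the affine space of representations over $\Oc$. It is acted on by $G_d=\prod_i\GL_{d_i}$, with Lie algebra $\gf_d$. Let $R$ be the ring of invariants, $\widehat R$ its completion at the origin of the special fibre, and $\widehat W_d=W_d\otimes_R\widehat R$.

Let $\mu=\sum_i\mu_i\in\widehat T$, where $\mu_i$ is a series of closed paths based at the vertex $i$. Paths define elements of a module of covariants, which is graded and finite over $R$. So $\mu$ converges to an equivariant map $\widehat W_d\to\gf_d$. We denote its zero scheme by $Z_d$, and the reduced fibre of $Z_d$ over the closed point of $\Spec\widehat R$ by $Z_d^{\nil}$. The points of $Z_d^\nil$ are the nilpotent representations over $k$ which satisfy $\mu=0$.

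\begin{definition}\label{def:relation}
We call $\mu$ a \emph{preprojective relation} if the following conditions hold.
\begin{enumerate}
\item[(Q1)] Modulo $\pi$ and paths of length $\geq3$ we have $\mu\equiv\sum_{a,b}\omega_{ab}\,ab$, where $(\omega_{ab})$ is an invertible skew-symmetric matrix indexed by the arrows.
\item[(Q2)] For every dimension vector $e$ we have $\tr\mu\in\mf I_e$. Here $\mf$ is the maximal ideal of the completed local ring of $W_e$ at the origin of the special fibre, and $I_e$ is the ideal generated by the entries of $\mu$.
\end{enumerate}
\end{definition}

Over $\Cb$, an analytic version of the next statement is due to Toda \cite{To18}.

\begin{proposition}[Local model]\label{prop:model}
Let $X$ be a family over $\Oc$, and let $x=\bigoplus_iE_i^{d_i}\in\M_v(k)$ with pairwise distinct stable sheaves $E_i$. Assume that every $c_1(E_i)$ comes from a line bundle on $X$. Then there are a preprojective relation $\mu$ on the Ext-quiver $Q$ of the $E_i$ and a morphism
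\[g\colon[Z_d/G_d]\to\BM_v\]
which is regular along $[Z_d^\nil/G_d]$ and maps this substack isomorphically onto $\BM_x$.
\end{proposition}

\begin{proof}
\underline{Step 1: the relation.} Let $\mathcal C$ be the category of coherent sheaves on the total space $X$ which are iterated extensions of the $E_i$. It is an $\Oc$-linear abelian category of finite length with simple objects $E_i$. By \cite[Chapter IV]{Ga} it is equivalent to the category of finite length modules over a basic pseudocompact $\Oc$-algebra $A$. We may write $A=\widehat T/J$ with $J\subset\nf^2+\pi\widehat T$. The algebra $A$ is the hull of the noncommutative deformations of the collection $(E_i)$.

We apply the usual obstruction calculus \cite{Lau}. Put $\bar J=J/(\nf J+J\nf)$. The obstruction to extending the universal family along the extension of $A$ by $\bar J$, taken modulo a high power of $\nf$, is a linear map
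\[\bigoplus_{i,j}\Ext^2_{X_k}(E_i,E_j)^\vee\to\bar J.\]
It is surjective, because the universal family cannot be extended to a larger quotient of $\widehat T$. Modulo $\pi$, its quadratic part is dual to the Yoneda product. By Serre duality, $\Ext^2(E_i,E_j)$ vanishes for $i\neq j$ and is identified with $k$ by the trace for $i=j$. So $J$ is generated by one element $\mu_i$ for each vertex. The pairing $\tr(a\circ b)$ on $\Ext^1$ is skew-symmetric and non-degenerate, which gives (Q1).

\medskip
\underline{Step 2: the trace is redundant.} Let $B$ be an Artinian local $\Oc$-algebra with residue field $k$. The equivalence of Step 1 has the following consequence:
\begin{equation}\label{eq:artin}
\{\text{$B$-flat sheaves on $X_B$ with closed fibre in $\mathcal C$}\}\simeq\{\text{continuous $A\otimes B$-modules, finite free over $B$}\}.
\end{equation}
Hence $\widehat\Oc_{W_e,0}/I_e$ is a minimal presentation of the hull of commutative deformations of $E=\bigoplus_iE_i^{e_i}$. The trace of an obstruction class for $E$ is the obstruction class for $\det E$ \cite{LO22}. The latter vanishes, since our hypothesis makes the Picard scheme of $X/\Oc$ smooth at $\det E$. The trace map $\Ext^2(E,E)\to H^2(\Oc_{X_k})$ is dual to the inclusion of scalars, so it is non-zero. Therefore
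\begin{equation}\label{eq:count}
\dim_kI_e/\mf I_e\leq\dim\Ext^2(E,E)-1=\dim\gf_e-1 .
\end{equation}
Thus $\tr(\xi\mu)\in\mf I_e$ for some $\xi\in\gf_e(\Oc)$ with non-zero reduction $\bar\xi$. Modulo $\pi$, the quadratic term of $\tr(\xi\mu)$ then vanishes. Its derivative with respect to $w_a$ is $\sum_b\omega_{ab}[w_b,\bar\xi]$, so $\bar\xi$ commutes with every representation $w$.

If the support of $e$ is connected and contains an arrow, this forces $\bar\xi$ to be scalar, and (Q2) follows. If the support is one vertex $i$ without loops, then $\mu$ acts by a constant, which is zero by \eqref{eq:count} applied to $E_i$. For general $e$ we sum over the connected components of the support.

\medskip
\underline{Step 3: the morphism.} Let $\mathcal V$ be the tautological bundle on $Z_d$, and $\mathcal A\subset\End(\mathcal V)$ the $\widehat R$-algebra generated by the paths. It is finite over $\widehat R$ and receives a continuous map from $A$. The quotients of $\mathcal A$ by the powers of the maximal ideal of $\widehat R$ correspond to a compatible system of objects of $\mathcal C$. By Grothendieck's existence theorem, this system comes from a coherent sheaf $\mathcal E$ on $X_{\widehat R}$ with a right $\mathcal A$-action. The functor $\mathcal E\otimes_{\mathcal A}-$ is exact on modules of finite length, hence exact by the local criterion of flatness.

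So $\mathcal E\otimes_{\mathcal A}\mathcal V$ is an equivariant flat family over $Z_d$. It is semistable along $Z_d^\nil$. Since every non-empty closed invariant subset of $Z_d$ meets $Z^\nil_d$, it is semistable everywhere. This defines $g$. By \eqref{eq:artin}, $g$ induces isomorphisms of completed local rings, on smooth atlases, at the closed points of $Z_d^\nil$. As all rings involved are excellent, $g$ is regular along $Z_d^\nil$.

By \eqref{eq:artin} again, $[Z_d^\nil/G_d]\to\BM_x$ is a surjective monomorphism. It remains to see that it is proper. After a finite extension, a $k[[t]]$-point of $\BM_x$ is an iterated extension of constant families $E_i\otimes k[[t]]$: one saturates a Jordan--H\"older filtration of the generic fibre and uses that the moduli spaces are separated. The corresponding representation over $k[[t]]$ is strictly triangular, so it is a point of $Z_d^\nil$. This verifies the valuative criterion.
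\end{proof}

\subsection{The fibres of the moduli map}

In this subsection $X$ is a surface over $k$ and $x=\bigoplus_{i=1}^nE_i^{d_i}\in\M_v(k)$. We put $g_i=v(E_i)^2/2+1$ and $\delta(x)=2\sum_ig_i$. The polystable sheaves of the same type as $x$ form a set of dimension $\delta(x)$. The following estimate is that of Crawley-Boevey \cite[Section 6]{CB}. We repeat the argument to show that it uses only Serre duality.

\begin{lemma}\label{lem:dim}
Assume that $g_i\geq2$ for all $i$. Then the stalk $(K_v)_x$ is concentrated in degrees $\leq-\delta(x)$. Its cohomology in degree $-\delta(x)$ vanishes if some $d_i>1$, and has dimension at most $n!$ otherwise.
\end{lemma}

\begin{proof}
Every sheaf $F$ in $\BM_x$ has a filtration $0=F_0\subset\dots\subset F_r=F$ with $F_s/F_{s-1}\cong E_{i_s}^{m_s}$ and $m_s=\dim\Hom(F_s,E_{i_s})>0$. Let $z_s=m_t$, where $t<s$ is the last index with $i_t=i_s$, and let $z_s=0$ if there is no such index. Then
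\[\dim\Ext^2(E_{i_s},F_{s-1})=\dim\Hom(F_{s-1},E_{i_s})\leq z_s.\]
For given $F_{s-1}$, the stack of extensions $F_s$ thus has dimension at most $m_s\langle v(E_{i_s}),v(F_{s-1})\rangle+m_sz_s-m_s^2$. Summing over $s$, the sheaves with a filtration of this type form a set of dimension at most
\[v^2/2-\sum_s\big(g_{i_s}m_s^2-m_sz_s\big).\]
The quadratic form $\sum_jy_j^2-\sum_jy_jy_{j+1}$ is positive definite. So the terms with $i_s=i$ contribute at least $(g_i-1)\sum_{i_s=i} m_s^2+1$ to the sum. This is at least $g_i$, with equality only if $d_i=1$. Hence $2\dim\BM_x\leq v^2-\delta(x)$, and the inequality is strict unless all $d_i=1$. In the latter case there are $n!$ types, and each gives an irreducible family because all $z_s$ vanish.
\end{proof}

\begin{lemma}\label{lem:purefibre}
Let $k=\Fp$. Assume either that all $d_i=1$, or that $v^2\leq 0$ and all $v(E_i)$ are proportional to $v$. Then $H^j_c(\BM_x,\Ql)$ is pure of weight $j$ for all $j$.
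\end{lemma}

\begin{proof}
We apply Proposition \ref{prop:model} to the constant family over $k[[\pi]]$. It suffices to stratify $\BM_x$ by stacks with pure cohomology.

If all $d_i=1$, every closed path acts by zero on a nilpotent representation. So $\BM_x$ is the stack of all nilpotent representations of $Q$ of dimension $d$. Consider its Harder--Narasimhan strata for a generic King stability. They are iterated vector bundle stacks over products of stacks $C\times B\Gm$, where $C$ is the nilpotent locus in a smooth moduli space of stable representations. The variety $C$ is projective, and the scaling action shows that it has the same cohomology as the ambient smooth variety. So its cohomology is pure.

In the second case there are two possibilities. If $v^2<0$, then $\BM_x$ is the classifying stack of a general linear group. If $v^2=0$, then $Q$ is a disjoint union of vertices with two loops $a,b$. By (Q2) for $E_i$, the series $\mu_i$ lies in the closed ideal generated by $[a,b]$, and by (Q1) it generates this ideal modulo $\pi$. So $\BM_x$ is a product of stacks of commuting nilpotent pairs $(a,b)$. We stratify by the Jordan type of $a$ and by the conjugacy class of the image of $b$ in the semisimple quotient of the centraliser algebra of $a$. Each stratum is the quotient of an affine space by a connected linear group, and hence is pure.
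\end{proof}

\subsection{On the existence of lifts}

\begin{lemma}\label{lem:lift}
Let $X$ be a K3 or abelian surface over $k$, where $k$ has characteristic $p>0$. Given three line bundles on $X$, one of which is ample, there is a finite extension $\Oc$ of the Witt ring $W(k)$ over which $X$ lifts together with the three line bundles.
\end{lemma}

\begin{proof}
For K3 surfaces this holds even for ten line bundles, see \cite[Proposition A.1]{LO15} and \cite[Proposition 1.5]{Ch}. We adapt the dimension count used there to abelian surfaces.

Let $\mathcal S$ be the moduli stack over $W(k)$ of abelian surfaces with three N\'eron--Severi classes, the first of which is a polarisation of the given degree. The deformation ring of an abelian surface is $W(k)[[t_1,\dots,t_4]]$, and each class imposes one equation because $h^2(\Oc_X)=1$. So every component of $\mathcal S$ through our point has dimension at least $2$.

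Suppose that such a component lies in characteristic $p$. It is quasi-finite over a moduli stack of polarised abelian surfaces, in which the locus of $p$-rank zero has dimension $1$ \cite[Theorem 4.1]{NO}. So it contains a $k$-point of positive $p$-rank which lies on no other component. The $p$-divisible group at this point is a product of copies of $\mu_{p^\infty}$ and $\mathbb Q_p/\Zb_p$, and of at most one factor $E[p^\infty]$ with $E$ a supersingular elliptic curve. On the last factor, every alternating pairing is a multiple of the Weil pairing. Lifting each factor separately, we obtain from the Serre--Tate theorem a lift to $W(k)$ to which all N\'eron--Severi classes extend. This is a contradiction.

Hence our point lies in the closure of the generic fibre of $\mathcal S$, which yields the lift of the three classes. The line bundles themselves lift because $\mathrm{Pic}^0$ is smooth.
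\end{proof}

\section{Computing the nearby cycles}\label{sec:nearby}

\subsection{Recollection on nearby cycles}

Let $\Lambda=\Zb/\ell^n$. For a complex $\mathcal F$ on a scheme or stack $Y$ over $\Oc$, the nearby cycles $\Psi\mathcal F$ are the restriction to $Y_k$ of the pushforward of $\mathcal F|_{Y_{\bar\eta}}$. The vanishing cycles $\Phi\mathcal F$ are the cone of $\mathcal F|_{Y_k}\to\Psi\mathcal F$. We abbreviate $\Phi_Y=\Phi\Lambda_Y$ and omit Tate twists.

We use these functors on schemes of finite type over complete noetherian local $\Oc$-algebras. There, $\Phi_Y$ is bounded by Gabber's affine Lefschetz theorem \cite[Expos\'e XV]{ILO}. The functor $\Phi$ commutes with proper pushforward. By smooth base change and Popescu's theorem, it also commutes with pullback along regular morphisms. In particular, the stalk of $\Phi_Y$ at a point depends only on the completed local ring, and it vanishes if this ring is formally smooth over $\Oc$.

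On schemes of finite type over $\Oc$, the functor $\Psi$ preserves perverse sheaves and commutes with Verdier duality and external products \cite[Section 4]{Il}.

\begin{lemma}[Cones]\label{lem:cone}
Assume that $\Phi_Y=0$. Let $s$ be a section of a vector bundle of rank $r$ on $Y$, with zero locus $Z$. Let $C$ be the zero locus of the function defined by $s$ on the dual bundle, and $\rho\colon C\to Y$ the projection.
\begin{enumerate}
\item[(a)] The complex $\Phi_C$ vanishes along the zero section.
\item[(b)] There is an exact triangle $\Phi_Z[1-2r]\to\rho_!\Phi_C\to\Phi_Z[-2r]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bar\rho\colon\mathbb PC\to Y$ be the projectivisation of $C$ and $\widetilde C\to\mathbb PC$ the tautological line bundle. The complement of the zero section is open in both $C$ and $\widetilde C$; call the inclusions $j$ and $\tilde\jmath$. By smooth base change, $\Phi(\tilde\jmath_!\Lambda)$ vanishes on the zero section of $\widetilde C$. Pushing forward along the proper map $\widetilde C\to C$, we see that $\Phi(j_!\Lambda)$ vanishes on $Y$. Hence $\Phi_C|_Y\cong\Phi_Y=0$, which is (a).

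By (a), we may compute $\rho_!\Phi_C$ on the complement of the zero section, which is a $\Gm$-torsor over $\mathbb PC$. So $\rho_!\Phi_C$ is an extension of $\bar\rho_*\Phi_{\mathbb PC}[-2]$ by $\bar\rho_*\Phi_{\mathbb PC}[-1]$. The cohomology sheaves of $\bar\rho_*\Lambda$ are $\Lambda_Y$ in degrees $0,2,\dots,2r-4$ and $\Lambda_Z$ in degree $2r-2$. Therefore $\bar\rho_*\Phi_{\mathbb PC}\cong\Phi_Z[2-2r]$.
\end{proof}

\subsection{Local acyclicity}

The following is Theorem \ref{thm:acyclic-intro}, stated for $(H,L)$-stability.

\begin{theorem}\label{thm:acyclic}
Let $X/\Oc$ and $x\in\M_v(k)$ be as in Proposition \ref{prop:model}. Then $\Phi((p_v)_!\Lambda)_x=0$. Consequently, the natural map $K_v|_{\M_{v,k}}\to\Psi K_v$ is an isomorphism at $x$.
\end{theorem}

Its proof is given after that of the corresponding statement for the local models.

\begin{lemma}[Key Lemma]\label{lem:key}
For every preprojective relation $\mu$ and every dimension vector $d$ we have
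\[R\Gamma_c\big([Z_d^\nil/G_d],\Phi_{Z_d}\big)=0.\]
\end{lemma}

\begin{proof}
Let $\widetilde Q$ be obtained from $Q$ by adding a loop at each vertex. Its stack of representations of dimension $e$ is $\Xf_e=[(W_e\times\gf_e)/G_e]$. Let $N$ be the GIT quotient of $\Xf_d$. The invariant function
\[f(w,\xi)=\tr\big(\xi\,\mu(w)\big)\]
descends to $N\otimes_R\widehat R$. Let $N_f$ be its zero locus and $N_f^\nil$ the fibre of $N_f$ over the closed point of $\Spec\widehat R$. For a morphism $q\colon\Yf\to N$ we write $\Yf_f$ and $\Yf_f^\nil$ for the pullbacks of $\Yf$ to these two schemes. We call $\Yf$ \emph{negligible} if $\Phi\big((q_*\Lambda)|_{N_f}\big)$ vanishes on $N_f^\nil$.

\medskip
\underline{Step 1:} \emph{for $d=e_1+\dots+e_n$, the stack $\Yf=\Xf_{e_1}\times\dots\times\Xf_{e_n}$ is negligible.}

Here $\Yf$ maps to $N$ by taking direct sums. It is a stack of representations of a disjoint union of copies of $\widetilde Q$, and its GIT quotient is finite over $N$. The pullback of $f$ is the function attached to the disjoint union of the copies of $\mu$, which is again a preprojective relation.

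By Construction \ref{con:frame}, the stalk to be computed at a geometric point $y$ of $N_f^\nil$ is $R\Gamma(q^{-1}(y),\Phi_{\Yf_f})$. The fibre $q^{-1}(y)$ is a finite disjoint union of stacks of representations with a fixed semisimplification. By Lemma \ref{lem:ss} below, $\Phi_{\Yf_f}$ vanishes at the semisimple points. By Lemma \ref{lem:contract}, its cohomology on $q^{-1}(y)$ is then zero.

\medskip
\underline{Step 2:} \emph{the framed moduli spaces are negligible.}

Fix $b$, and let $P_e$ be the space of representations of $\widetilde Q$ of dimension $e$ together with $b$ generating vectors. We show by induction on $e_0$ that
\[P_{e_0}\times\Xf_{e_1}\times\dots\times\Xf_{e_n}\]
is negligible whenever $e_0+\dots+e_n=d$. The case $e_0=0$ is Step 1.

The representations of dimension $e_0$ with $b$ arbitrary vectors form a vector bundle over $\Xf_{e_0}$. As in \cite{ER}, we stratify it by the dimension vector $e'$ of the subrepresentation generated by the vectors. The open stratum is $P_{e_0}$. The stratum for $e'$ is a vector bundle stack over $P_{e'}\times\Xf_{e_0-e'}$, compatibly with the maps to the GIT quotient. In particular, all strata are smooth over $\Oc$.

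We multiply by $\Xf_{e_1}\times\dots\times\Xf_{e_n}$. The total space is negligible by Step 1 and homotopy invariance, and the strata with $e'\neq e_0$ are negligible by induction. By the Gysin triangles, $q_*\Lambda$ for the open stratum is an iterated cone of shifts of the complexes $q_*\Lambda$ for these stacks. So the open stratum is negligible as well.

\medskip
\underline{Step 3:} \emph{conclusion.}

In particular $P_d$ is negligible. Since it is proper over $N$, we obtain $R\Gamma_c((P_d)_f^\nil,\Phi_{(P_d)_f})=0$. Letting $b$ tend to infinity gives
\[R\Gamma_c\big((\Xf_d)_f^\nil,\Phi_{(\Xf_d)_f}\big)=0.\]
Now $(\Xf_d)_f$ is the cone attached to the section $\mu$ on $Y=[\widehat W_d/G_d]$. We have $\Phi_Y=0$ because $\widehat W_d\to W_d$ is regular. By Lemma \ref{lem:cone}(b), the complex $D=R\Gamma_c([Z_d^\nil/G_d],\Phi_{Z_d})$ satisfies $D\cong D[2]$. As $D$ is bounded above, it is zero.
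\end{proof}

Two lemmas were used in Step 1. The first is the only place in this section where (Q1) and (Q2) are needed.

\begin{lemma}[Semisimple points]\label{lem:ss}
Let $\mu$ be a preprojective relation and $C=\{f=0\}\subset\widehat W_d\times\gf_d$. Let $(w,\xi)$ be a geometric point of $C$ over the closed point of $\Spec\widehat R$, so that $w$ is nilpotent. If $(w,\xi)$ is a semisimple representation of $\widetilde Q$, then $\Phi_C$ vanishes at $(w,\xi)$.
\end{lemma}

\begin{proof}
If a partial derivative of $f$ is non-zero at $(w,\xi)$, then $C$ is formally smooth over $\Oc$ at this point and we are done. Assume that all of them vanish. By (Q1), the derivatives with respect to the arrows give, for every arrow $a$, an equation
\[[w_a,\xi]=\sum_{\gamma,\gamma'}c_{\gamma,\gamma'}\ \gamma(w)\,\xi\,\gamma'(w),\]
where $\gamma,\gamma'$ are paths whose lengths add up to at least $2$.

Let $\mathfrak r$ be the ideal generated by the arrows of $Q$, and $u$ a vector with $\mathfrak ru=0$. Applying the equations to $u$, we find $\mathfrak r\,\xi u\subset\mathfrak r^2\xi u$. Since $w$ is nilpotent, this gives $\mathfrak r\,\xi u=0$. So the socle of $w$ is stable under $\xi$. By semisimplicity it has a complement which is stable under $w$. This complement has zero socle, so it is zero. We conclude that $w=0$ and that $\xi$ is semisimple.

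After conjugation, $\xi$ acts by pairwise distinct scalars on the blocks of a decomposition $d=e_1+\dots+e_n$. Let $\lf=\prod_j\gf_{e_j}$, and let $\mathfrak z\cong\mathbb A^n$ be its subspace of block scalars. The conjugation map $G_d\times\lf\to\gf_d$ is smooth at $(1,\xi)$ and $f$ is invariant. We may therefore replace $C$ by its intersection with $\widehat W_d\times\lf$.

Write $W_d=W^0\oplus W^+\oplus W^-$ for the block diagonal, upper and lower triangular parts. The function $f$ is invariant under the torus of block scalars. Hence it has no linear term in $W^+\oplus W^-$, and its quadratic term pairs $W^+$ with $W^-$. This pairing is perfect at $(0,\xi)$ by (Q1), since $\operatorname{ad}\xi$ is invertible on $W^\pm$. The formal Morse lemma for a perfect pairing holds in every characteristic. It provides formal coordinates in which
\[f=f_0+\sum_i x_iy_i,\qquad f_0=f|_{W^0\times\lf}.\]

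Choose a complement $\lf'$ of $\mathfrak z$ in $\lf$. On $W^0$ the matrix $\mu$ is block diagonal, with blocks $\mu^{(j)}$. By (Q2) and Nakayama's lemma, the ideal of its entries in $\widehat\Oc_{W^0,0}$ is generated by the functions $\tr(\zeta\mu)$ with $\zeta\in\lf'$. By (Q2) again,
\[\tr\mu^{(j)}=\tr(c_j\mu)\quad\text{for some }c_j\in\mf\otimes\lf'.\]
Write the variable in $\lf$ as $t+\zeta$ with $t=(t_j)\in\mathfrak z$ and $\zeta\in\lf'$, and substitute $\zeta'=\zeta+\sum_jt_jc_j$. Then
\[f=\tr\big(\zeta'\mu(w^0)\big)+\sum_i x_iy_i .\]
This function is linear in $(\zeta',x)$, with coefficients depending only on $(w^0,y)$. Our point lies on the zero section $\zeta'=0$, $x=0$. Since the stalk of $\Phi_C$ depends only on the completed local ring, it vanishes by Lemma \ref{lem:cone}(a).
\end{proof}

\begin{lemma}[Contraction]\label{lem:contract}
Let $y$ be a semisimple representation of a quiver over an algebraically closed field in which $\ell$ is invertible. Let $\mathfrak N$ be the st stack of representations with semisimplification $y$. If $\mathcal F\in D^+(\mathfrak N,\Lambda)$ has zero stalk at $y$, then $R\Gamma(\mathfrak N,\mathcal F)=0$.
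\end{lemma}

\begin{proof}
We partition $\mathfrak N$ into finitely many constructible subsets according to the layers $(y_1,\dots,y_m)$ of the socle filtration. The subset with $m=1$ is the point $y$. By d\'evissage, we may assume that $\mathcal F$ vanishes outside a single subset with $m>1$.

Let $\mathfrak F$ be the stack of representations with a filtration whose graded pieces are isomorphic to $y_1,\dots,y_m$. It is proper over $\mathfrak N$, because semisimple orbits are closed. A filtration with semisimple layers is contained in the socle filtration, so the fibres over our subset are single points. Hence $R\Gamma(\mathfrak N,\mathcal F)=R\Gamma(\mathfrak F,\mathcal F)$.

We have $\mathfrak F=[V/\Gamma]$, where $V$ is the affine space of block triangular representations with diagonal blocks $y_i$, and $\Gamma$ is the group of block triangular matrices preserving $V$. A cocharacter of $\Gamma$ contracts $V$ to the split representation $y$. By the contraction principle for $\Gm$-equivariant complexes, $R\Gamma(V,\mathcal F)=\mathcal F_y=0$. The equivariant cohomology then vanishes too.
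\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:acyclic}]
Construction \ref{con:frame} and Proposition \ref{prop:model} give
\[\Phi\big((p_v)_!\Lambda\big)_x\cong R\Gamma_c(\BM_x,\Phi_{\BM_v})\cong R\Gamma_c\big([Z_d^\nil/G_d],\Phi_{Z_d}\big).\]
The right-hand side is zero by Lemma \ref{lem:key}. The statement about $K_v$ follows by passing to the limit over $n$ in each degree.
\end{proof}

\section{BPS sheaves in positive characteristic}\label{sec:bps}

From now on $k$ has characteristic $p>0$ and $\Oc$ has characteristic zero. Results over $\Cb$ apply over $\bar\eta$ by the Lefschetz principle.

\subsection{Generic stability conditions}

Let $\IC_v$ be the intermediate extension to $\M_v$ of the constant sheaf $\Ql[v^2+2]$ on the stable locus. We state the complex theorem in Verdier dual form. In \cite{Da24,DHS22,DHS23} it is proven for abelian $2$-Calabi--Yau categories with good moduli spaces, and it applies to $(H,L)$-stability as well.

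\begin{theorem}[Davison, Davison--Hennecart--Schlegel Mejia]\label{thm:DHS}
Over $\Cb$, the complex $K_v$ is pure, and \eqref{eq:int} holds for semisimple perverse sheaves $\BPS_v$. If the stability condition is generic for $v=mv_0$ with $v_0$ primitive, these are given as follows.
\begin{enumerate}
\item[(i)] If $v_0^2>0$, then $\BPS_v$ is the degree $m$ part of the free Lie algebra on $\bigoplus_{j\geq 1}\IC_{jv_0}$.
\item[(ii)] If $v_0^2=0$, then $\BPS_v$ is the pushforward of $\IC_{v_0}$ along $E\mapsto E^{\oplus m}$.
\item[(iii)] If $v_0^2<0$, then $\BPS_{v_0}=\IC_{v_0}$, and $\BPS_v=0$ for $m>1$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:generic}
Let $X$ be a family over $\Oc$ whose stability condition is generic for $v=mv_0$ on the special fibre, with $v_0$ primitive. Assume that $c_1(v_0)$ comes from a line bundle on $X$. For $w\preceq v$ put $\BPS_w=\Psi\,\BPS_{w,\bar\eta}$.

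These are semisimple perverse sheaves on the special fibre. They satisfy \eqref{eq:int} in degrees $\preceq v$ and are described by (i)--(iii). If $k=\Fp$, then $K_v$ is pure of weight $0$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:acyclic}, we have $K_{w,k}\cong\Psi K_{w,\bar\eta}$ for all $w\preceq v$. The direct sum maps are finite, so $\Psi$ commutes with $\Sym_\boxdot$. This gives \eqref{eq:int}. The stable loci are smooth over $\Oc$ by \eqref{eq:count}. In particular $\M_{v_0}$ is smooth, so that (ii) and (iii) specialise.

For (i) we have to show that $J_w=\Psi\IC_{w,\bar\eta}$ equals $\IC_{w,k}$, and it suffices to treat $w=v$. The perverse sheaf $J_v$ is self-dual, and it is constant on the stable locus. By \eqref{eq:int} and the Poincar\'e--Birkhoff--Witt theorem, $K_v$ has the direct summand
\[\bigoplus_{r\geq1}\ \bigoplus_{w_1+\dots+w_r=v}J_{w_1}\boxdot\dots\boxdot J_{w_r}.\]

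Let $x=\bigoplus_{i=1}^nE_i^{d_i}$ be strictly polystable. We claim that $(J_v)_x$ is concentrated in degrees $<-\delta(x)$. If some $d_i>1$, this follows at once from Lemma \ref{lem:dim}. Otherwise $n\geq2$, and each ordering of the $E_i$ contributes a line in degree $-\delta(x)$ to the stalk of the terms with $r=n$. By Lemma \ref{lem:dim}, these $n!$ lines exhaust $\mathcal H^{-\delta(x)}(K_v)_x$. So the term with $r=1$ contributes nothing, which proves the claim.

A subvariety of $\M_v$ with general point $x$ has dimension at most $\delta(x)$. The claim therefore shows that $J_v$ has no non-zero quotient supported outside the stable locus. By duality it has no such subobject either. Thus $J_v=\IC_v$. Semisimplicity of the $\BPS_w$ follows from (i)--(iii).

Finally let $k=\Fp$. We now know that $K_v$ is geometrically a direct sum of shifted simple perverse sheaves. Choose a model over a finite field, and let $\mathcal P$ be a simple constituent of ${}^{\mathrm p}\mathcal H^i(K_v)$, with support of dimension $s$. It is pure of some weight \cite[5.3.4]{BBD}. At a general point $x$ of its support, $\mathcal H^{-s}(\mathcal P)_x$ is a non-zero Frobenius subquotient of $\mathcal H^{i-s}(K_v)_x$, because of the geometric splitting.

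If $v_0^2>0$, the supports are the images of the direct sum maps, so $x$ has no repeated summand. Hence Lemma \ref{lem:purefibre} applies to $x$ in all cases. It shows that $\mathcal H^{i-s}(K_v)_x$ has weight $i-s$. So $\mathcal P$ has weight $i$, and $K_v$ is pure of weight $0$.
\end{proof}

The proof shows in particular that the intersection Betti numbers of $\M_v$ are the same on both fibres.

\subsection{Wall-crossing}\label{sub:wall}

We now restore the superscript $L$. Symbols without it refer to Gieseker stability.

Among the classes $w\preceq v$, the ray of $w$ is determined by $c_1(w)/a(w)$. So for $L$ outside finitely many hyperplanes, $\nu(w)=\nu(w')$ holds for $w,w'\preceq v$ only if $w$ and $w'$ are proportional. We then say that $L$ \emph{separates} $v$. In this case $(H,L)$ is generic for every $w\preceq v$.

\begin{proof}[Proof of Theorem \ref{thm:int}]
Fix $v$ and choose $L$ separating $v$. For each $w\preceq v$, Lemma \ref{lem:lift} provides a lift of $X$ together with $H$, $L$ and the first Chern class of the primitive vector on the ray of $w$. So Proposition \ref{prop:generic} applies to every $K^L_w$. The resulting sheaves $\BPS_w^L$ do not depend on the lifts, by (i)--(iii). We put
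\[\BPS_w=c_*\BPS_w^L .\]
By the decomposition theorem, this is a direct sum of shifted simple perverse sheaves.

We stratify $\BM_v$ by the Harder--Narasimhan type $(w_1,\dots,w_r)$ with respect to $\nu$. If $F_i$ and $F_j$ are semistable with $\nu(F_i)>\nu(F_j)$, then $\Ext^2(F_j,F_i)=\Hom(F_i,F_j)^\vee=0$. Up to a universal homeomorphism, each stratum is therefore an iterated vector bundle stack of rank $\sum_{i<j}\langle w_i,w_j\rangle$ over $\prod_i\BM^L_{w_i}$. It follows that $K_v$ is an iterated extension of the complexes
\begin{equation}\label{eq:HN}
c_*K^L_{w_1}\boxdot\dots\boxdot c_*K^L_{w_r},\qquad w_1+\dots+w_r=v,\quad\nu(w_1)>\dots>\nu(w_r).
\end{equation}
By Proposition \ref{prop:generic}, their direct sum is the degree $v$ part of the right-hand side of \eqref{eq:int}.

The same argument applies in characteristic zero, where the extension splits by purity. Since \eqref{eq:int} determines the BPS sheaves by induction on $v$, we have $\BPS_{w,\bar\eta}\cong c_*\BPS^L_{w,\bar\eta}$; this is the wall-crossing formula of \cite{DM,To}. As $c$ is proper, the lift chosen for $w$ satisfies
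\begin{equation}\label{eq:sp}
\BPS_w\cong\Psi\,\BPS_{w,\bar\eta}.
\end{equation}
In particular $\BPS_w$ is perverse. So the complexes \eqref{eq:HN} lie in even perverse degrees, and ${}^{\mathrm p}\mathcal H^i(K_v)$ is an iterated extension of their perverse cohomology sheaves of degree $i$. To prove (a), it remains to show that $K_v$ is a direct sum of shifted simple perverse sheaves.

If $k=\Fp$, the complexes \eqref{eq:HN} are pure of weight $0$, and hence so is $K_v$. This proves (b), and the splitting follows from \cite[5.3.8 and 5.4.5]{BBD}.

For general $k$, we spread $(X,H)$ out over a smooth variety $S$ over a finite field and fix a bounded perverse truncation of $K_v$. After shrinking $S$, the truncation and its dual commute with passage to fibres. By (b) it is pure on every closed fibre, and hence it is pure. So it splits on the geometric generic fibre. The splittings of the truncations yield a splitting of $K_v$, because Ext-groups between perverse sheaves on $\M_v$ vanish above a fixed degree.

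Uniqueness in (a) follows by induction on $v$, and it shows that $\BPS_v$ does not depend on $L$. Part (c) is Proposition \ref{prop:generic} with trivial $L$.
\end{proof}

\section{The proof of $\chi$-independence}\label{sec:chi}

\subsection{Specialisation}

\begin{proof}[Proof of Theorem \ref{thm:chi}]
Choose a line bundle $L$ which separates both $(0,\beta,\chi)$ and $(0,\beta,\chi')$. Let $\beta_0$ be the primitive class on the ray of $\beta$. By Lemma \ref{lem:lift}, we can lift $(X,H,L,\beta_0)$ to a ring $\Oc$ of characteristic zero. Then \eqref{eq:sp} holds on this lift for both Mukai vectors.

The scheme $B_\beta$ and the proper maps $h$ are defined over $\Oc$. On the generic fibre, the map from $B_\beta$ to the Chow variety used in \cite{DHKSV} is proper and bijective. Theorem \ref{thm:DHKSV} now gives
\[h_*\BPS_{\beta,\chi}\cong\Psi\big(h_*\BPS_{\beta,\chi,\bar\eta}\big)\cong\Psi\big(h_*\BPS_{\beta,\chi',\bar\eta}\big)\cong h_*\BPS_{\beta,\chi'}.\]

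To compare two polarisations $H$ and $H'$, we may therefore assume that $\chi=1$. Then all semistable sheaves are stable, and $L$ can be taken to be trivial. We lift $(X,H,H',\beta_0)$ and apply Theorem \ref{thm:DHKSV} in the same way.
\end{proof}

\subsection{Higgs bundles}

Let $C$ be a smooth projective curve of genus $g\geq2$ over $k$. For $v=(r,d)$, let $\BM_v\to\M_v$ now denote the stack and the moduli space of semistable Higgs bundles of rank $r$ and degree $d$, see \cite{La14}. We put $v^2=r^2(2g-2)$ and write $h$ for the Hitchin map, which is proper.

\begin{theorem}\label{thm:higgs}
All three parts of Theorem \ref{thm:int} hold for Higgs bundles on $C$, with no genericity condition in (c). For all $r\geq1$ and $d,d'\in\Zb$ there is an isomorphism $h_*\BPS_{r,d}\cong h_*\BPS_{r,d'}$.
\end{theorem}

\begin{proof}
We lift $C$ to $\Oc=W(k)$ and regard Higgs bundles as properly supported sheaves on the symplectic surface $T^*C$. All classes of a given slope are proportional and have positive square. The proof of Proposition \ref{prop:model} then goes through with two changes. First, Grothendieck's existence theorem is applied on $C$. Second, we need another proof of \eqref{eq:count}.

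Choose a point $z\in C(\Oc)$. The stack of semistable Higgs bundles twisted by $\omega_C(z)$ is smooth over $\Oc$ of relative dimension $r^2(2g-1)$. Indeed, the obstruction space at $E$ is dual to the space of Higgs morphisms $E\to E(-z)$, which is zero by semistability. Inside this stack, $\BM_v$ is the locus where the residue at $z$ vanishes. The residue is traceless by the residue theorem, so this locus is locally given by $r^2-1$ equations. Since
\[r^2(2g-1)-(r^2-1)=v^2+1=\dim\Ext^1(E,E)-\dim\Hom(E,E)-\big(\dim\Ext^2(E,E)-1\big),\]
a minimal presentation of the hull of $E$ has at most $\dim\Ext^2(E,E)-1$ relations. This is \eqref{eq:count}.

Theorem \ref{thm:DHS}(i) holds for complex Higgs bundles by \cite{DHS22}. So Theorem \ref{thm:acyclic} and Proposition \ref{prop:generic} apply without change. They give the first assertion, together with $\BPS_v\cong\Psi\,\BPS_{v,\bar\eta}$. Over $\Cb$, the isomorphism $h_*\BPS_{r,d}\cong h_*\BPS_{r,d'}$ is the theorem of Kinjo--Koseki \cite{KK}. Applying $\Psi$ to it completes the proof.
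\end{proof}

\end{document}
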